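\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\qed}{\hfill\ensuremath{\Box}}
\newenvironment{proof}{\noindent{\bf Proof:}\ }{\qed\par\vskip 4mm\par}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tow}{\mathrm{tow}}

\begin{document}
\title{Projective Clustering in Linear Time: No Coreset Needed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give the first linear time approximation schemes for projective clustering of arbitrary real inputs. Given $n$ points in $\R^d$, the task is to find $k$ affine subspaces of dimension $j$ that minimize the sum of $z$-th powers of the distances, for a constant $z\ge1$, or the maximum distance. We compute a $(1+\epsilon)$-approximation in $f(j,k,\epsilon)\cdot nd$ time on a real RAM. For general $j$ and $k$, earlier schemes took $d\cdot n^{\poly(jk/\epsilon)}$ time or needed integer coordinates of bounded size. For the maximum distance we also find $f(j,k,\epsilon)$ input points whose optimal cost is within a factor $1+\epsilon$ of that of the whole input.

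We lower the dimension with the subspace augmentation technique of Sohler and Woodruff \cite{SW18}, which we extend to the maximum distance. In low dimension, where small strong coresets still do not exist, we use a Ramsey-type lemma that merges several solutions, each of which may fail on some points, into one that serves all points.
\end{abstract}

\section{Introduction}
Projective clustering describes a point set by a few low dimensional flats (affine subspaces). Given points $p_1,\dots,p_n\in\R^d$, one looks for flats $F_1,\dots,F_k$ of dimension $j$ that minimize $\sum_i\min_t\dist(p_i,F_t)^z$. The case $z=\infty$ stands for the objective $\max_i\min_t\dist(p_i,F_t)$. For $j=0$ this includes $k$-median, $k$-means and $k$-center. For $k=1$ it includes principal component analysis and its robust variants. It is NP-hard to decide whether points in the plane lie on $k$ lines \cite{MT82}, so unless P$=$NP no approximation algorithm runs in time polynomial in $k$. One therefore fixes $j$, $k$ and the accuracy $\epsilon$, and asks how the running time must grow with $n$ and $d$.

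Linear time schemes are known for $j=0$ \cite{BHI02,KSS10} and for $k=1$ \cite{HV04,SV07}. For $j=1$ there are near-linear schemes in fixed dimension \cite{APV05,FFS06}. In each of these cases there are small \emph{strong coresets} in fixed dimension, that is, weighted subsets that approximate the cost of every solution. For $k=1$ and finite $z$, Sohler and Woodruff \cite{SW18} removed the dimension from the coreset size, and the bounds have since been sharpened considerably \cite{WY24,LMW26}.

The picture changes once $j\ge2$ and $k\ge2$. Har-Peled \cite{H04} showed that small strong coresets do not exist for two planes in $\R^3$. He gave a near-linear scheme for that one case, with $z=\infty$, and described it as a first step towards general $k$. Later near-linear schemes restrict the input. Edwards and Varadarajan \cite{EV05} and Varadarajan and Xiao \cite{VX12} assume integer coordinates of size at most $\Delta$; see also \cite{FSS13,TWZBF22}. Their coresets have a size that is a power of $\log\Delta$, with an exponent that grows with $j$ and $k$. Ding and Xu \cite{DX12} obtain linear time if a fraction of the points may be discarded, or under a regularity assumption. For unrestricted inputs, the best schemes we know of take $d\cdot n^{\poly(jk/\epsilon)}$ time \cite{HV02,DRVW06,DV07}.

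This leaves the question of whether projective clustering has a near-linear time approximation scheme for all $j$ and $k$, with no assumption on the points. To our knowledge this was open even for three planes in $\R^3$, as was the weaker question of whether the exponent of $n$ can be made independent of $j$ and $k$.

\subsection{Our Contributions}
We answer both questions. For every rational constant $z\ge1$ (Theorem \ref{thm:sum}) and for $z=\infty$ (Theorem \ref{thm:max}), we give a randomized algorithm that returns a $(1+\epsilon)$-approximation in time
$$f(j,k,\epsilon)\cdot(\nnz(P)+n+d),$$
where $\nnz(P)\le nd$ is the number of non-zero input coordinates. The algorithm returns at most $k$ flats of dimension at most $j$, discards no points, and has no dependence on the size or spread of the coordinates.

For $z=\infty$ we also obtain a Helly-type theorem that is independent of the dimension (Corollary \ref{cor:helly}). If every $f(j,k,\epsilon)$ of the points lie within distance $\tau$ of some $k$ flats of dimension $j$, then all points lie within distance $(1+\epsilon)\tau$ of some $k$ such flats. So although no small subset preserves the cost of every solution, a small subset preserves the optimum.

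Our function $f$ is very large: it is a tower of exponentials of height $O(j)$ with $k/\epsilon$ on top. We do not know whether a singly exponential function is possible. We work in the real RAM model described in Section \ref{sec:prelim}.

\subsubsection{Dimensionality Reduction}
The technique of \cite{SW18} has two parts. First, a subspace $S$ is enlarged until no extension by a few dimensions makes noticeable progress. Second, every point is replaced by its projection onto $S$ and one extra coordinate, which holds its distance to $S$. For finite $z$ this leaves an instance of bounded dimension that contains a nearly optimal solution. (Adaptive sampling \cite{DV07} also finds such a subspace, and we use it to pick the new directions.)

The guarantee of \cite{SW18} is that the projections onto $S$ and onto $S+V$ are close for \emph{every} low dimensional $V$. This fails for $z=\infty$. If the input is an orthonormal basis and $\dim S\ll n$, then some input point is almost orthogonal to $S$, and adding it to $S$ moves its projection by almost $1$. We therefore measure progress against one unknown optimal solution. Lemma \ref{lem:progress} gives a bounded potential, for all $z$ at once, that drops whenever we add a point that this solution serves badly after being projected onto $S$. The difficulty for $z=\infty$ is to find such a point, and we return to it below.

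\subsubsection{Merging Solutions}
The following variant of Har-Peled's example shows what goes wrong in low dimension. For a large number $\Lambda$ let $p_i=(\Lambda^i,\Lambda^{n+1-i},0)$, and let $F^s$ consist of the two planes $x_3=\Lambda^{-s}x_1$ and $x_3=\Lambda^{s-n-1}x_2$. The distance from $p_i$ to $F^s$ is about $\Lambda^{-|i-s|}$. Thus $p_s$ alone determines the cost of $F^s$, and a strong coreset can omit no point. However, the solutions $F^s$ have a common limit, the plane $x_3=0$, which is better than all of them.

We show that such a limit always exists. Among sufficiently many solutions one can find $m$, and a new solution $F^*$, with the following property. For every point $p$ in space, $\dist(p,F^*)\le(1+\epsilon)\dist(p,F^s)$ holds for all but $c$ of the $m$ solutions $F^s$, where $c$ does not depend on $m$. This is Lemma \ref{lem:merge}. To prove it we pass to nearly parallel flats, so that distances become norms of affine functions of the parameters. We then use Ramsey's theorem to find a subsequence on which these functions have a basis whose members grow at very different rates. Subsequences of this kind appear in work of Bukh and Matou\v{s}ek \cite{BM14}, Bukh, Loh and Nivasch \cite{BLN17}, and P\'or \cite{P18}. We include a short proof of what we need.

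\subsubsection{Clustering for Sums of Powers of Distances}
Given any distribution on the points, a random sample yields a solution that is nearly optimal once we excuse a set of points of probability $\delta$. This follows the robust approximations of Feldman and Langberg \cite{FL11}. We can afford $\delta=n^{-\gamma}$ for a small constant $\gamma$, since the sample is then still small enough for exhaustive search. We multiply the weight of every excused point by $1/\delta$ and repeat, as in Clarkson's algorithm \cite{C95} with the large multiplier of \cite{AKZ19}.

After a constant number of rounds each point has been excused at most $1+1/\gamma$ times. This bound does not depend on the number of rounds, so we can run enough rounds to apply the merging lemma. The merged solution needs no excuses. Turning a vote among hypotheses into a single hypothesis by a Helly-type property is also a theme in proper learning \cite{BHMZ20}.

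\subsubsection{Clustering for the Maximum Distance}
For $z=\infty$ we combine the merging lemma with the method behind $(p,q)$-theorems \cite{AK92,M04}. This lets the low dimensional algorithm return, along with its solution, a bounded set of points that certifies near-optimality within $S$. If $S$ does not yet contain a good solution, one of these points must lower the potential. We try each of them as the next direction of $S$, which gives a search tree of bounded size.

\subsubsection{Outline}
Section \ref{sec:prelim} fixes notation and collects the tools we use. Section \ref{sec:dim} contains the dimensionality reduction and Section \ref{sec:merge} the merging lemma. The algorithms for finite $z$ and for $z=\infty$ are in Sections \ref{sec:sum} and \ref{sec:max}.

\section{Preliminaries}\label{sec:prelim}
The input is $P=\{p_1,\dots,p_n\}\subseteq\R^d$, integers $j,k\ge1$, and $\epsilon\in(0,1]$ with $1/\epsilon$ an integer. We write $|x|$ for the Euclidean norm. A \emph{solution} is a tuple $F=(F_1,\dots,F_k)$ of flats of dimension at most $j$, and $\dist(p,F)=\min_t\dist(p,F_t)$. For $Q\subseteq P$ let $\cost(Q,F)$ be the $\ell_z$-norm of the vector $(\dist(p,F))_{p\in Q}$. Since $z$ is a constant, taking the $z$-th root does not affect the existence of an approximation scheme. Let $\opt(Q)$ be the least cost of a solution. Every solution lies in a linear subspace of dimension at most $K=k(j+1)$.

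For a linear subspace $S$, let $\Pi_S$ be the orthogonal projection onto $S$, let $e_i(S)=\dist(p_i,S)$, and let $S+p$ be the span of $S$ and $p$. Let $\opt_S(Q)$ be the least cost of a solution contained in $S$. All these minima are attained, because we may assume that every flat meets a fixed large ball. If $F$ lies in $S$, then
\begin{equation}\label{eq:extra}
\dist(p_i,F)^2=\dist(\Pi_Sp_i,F)^2+e_i(S)^2 .
\end{equation}
So if $\dim S=D$, the $D$ coordinates of $\Pi_Sp_i$ and the extra coordinate $e_i(S)$ are all we need to know about $p_i$. We call these the \emph{reduced coordinates}. If $S$ is spanned by $D$ given points, they can be computed in $\poly(D)\cdot(\nnz(P)+n+d)$ time.

Let $\tow_0(x)=x$ and $\tow_{u+1}(x)=2^{\tow_u(x)}$. The letter $f$ stands for any quantity that is at most $\tow_{O(j)}(k/\epsilon)$, where the hidden constant may depend on $z$. Our machine performs arithmetic and comparisons on reals, finds the real roots of a polynomial of degree at most $f$, and draws a uniform number from $[0,1]$, each at unit cost.

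The next four claims are elementary and are proved in the Appendix.

\begin{claim}\label{cl:graph}
Let $F$ be a $j$-dimensional flat in $\R^j\times\R^{D-j}$. Suppose that the orthogonal projections onto the direction space of $F$ and onto $\R^j\times\{0\}$ differ by at most $\eta<1$ in operator norm. Then $F=\{(u,Lu+o):u\in\R^j\}$ for a matrix $L$ and a vector $o$, and $|q-Lu-o|\le\dist((u,q),F)/\sqrt{1-\eta^2}$ for all $(u,q)$.
\end{claim}

\begin{claim}\label{cl:cross}
Let $w_1,\dots,w_5$ be vectors in a plane with an alternating bilinear form, and write $[ab]$ for its value on $(w_a,w_b)$. If $[ab]>0$ for all $a<b$, then at least one of $\frac{[13][24]}{[12][34]}$ and $\frac{[24][35]}{[23][45]}$ is at least $2$.
\end{claim}

\begin{claim}\label{cl:dominant}
Let $g_0,\dots,g_{\rho-1}$, with $\rho\le r$, be positive functions on a finite ordered set. Suppose that each ratio $g_{a+1}/g_a$ at least doubles from every element to the next. Let $0<\eta\le1$. For any reals $y_a$, all but $r^2(1+\log_2(r/\eta))$ elements $s$ satisfy
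$$(1-\eta)\max_a|y_ag_a(s)|\le\Big|\sum_ay_ag_a(s)\Big|\le(1+\eta)\max_a|y_ag_a(s)|.$$
\end{claim}

\begin{claim}\label{cl:vc}
Let $\dim S=D\ge1$ and $\lambda_1,\dots,\lambda_n>0$. Consider the sets $\{i:\dist(p_i,F)>t\lambda_i\}$, for solutions $F$ in $S$ and $t\ge0$. This set system and its dual have VC-dimension at most $v$, for an integer $v=\Theta(kD^2\log(2kD))$.
\end{claim}

We also use three known results.

\begin{fact}[\cite{LLS01}]\label{fact:sample}
Consider a set system of VC-dimension at most $v$ and a distribution $\mu$ on its ground set. Draw $N\ge C(v+\log(1/\beta))/\alpha^2$ independent samples, where $C$ is an absolute constant. With probability at least $1-\beta$, the fraction of samples in every set is within $\alpha$ of the measure of that set.
\end{fact}

\begin{fact}[\cite{R92}; Chapters 13 and 14 of \cite{BPR06}]\label{fact:alg}
Given $N\ge v$ real polynomials of degree at most $4$ in at most $v$ variables, one can find in $N^{O(v)}$ time a point for each sign vector that the polynomials attain. In the same time one can compute the infimum of one variable over a set that is defined by a polynomial time condition on the signs.
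\end{fact}

To apply this fact we describe a flat in $S\cong\R^D$ by a point $o$ and a matrix $\Pi$ with $\Pi=\Pi^T=\Pi^2$ and trace at most $j$. The squared distance of $x$ to the flat is $|(I-\Pi)(x-o)|^2$. We take the $v$ of Claim \ref{cl:vc} to be larger than the number $k(D^2+D)$ of variables.

\begin{fact}[Ramsey's theorem \cite{ER52}]\label{fact:ramsey}
If the $u$-element subsets of a set of size $\tow_{O(u)}(m+q)$ are colored with $q$ colors, then some $m$ elements have all their $u$-element subsets in one color.
\end{fact}

\section{Dimensionality Reduction}\label{sec:dim}
In this section $z$ may be finite or infinite. We grow $S$ one input point at a time.

\begin{algorithm}[H]
\caption{Subspace Augmentation}
\begin{algorithmic}[1]
\Procedure{Augment}{$P,T$}
\State $S=\{0\}$
\For{$T$ rounds, stopping early if $S$ contains $P$}
\State If $z<\infty$, pick $i$ with probability proportional to $e_i(S)^z$
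\State If $z=\infty$, pick any $i$ that maximizes $e_i(S)$
\State $S=S+p_i$
\EndFor
\State \Return $S$
\EndProcedure
\end{algorithmic}
\end{algorithm}

The first $K$ rounds give a crude approximation. This is known \cite{HV04,SV07,DV07}, and we repeat the argument to cover all $z$ at once.

\begin{lemma}\label{lem:start}
Let $S$ be the output of {\sc Augment}$(P,K)$. If $z<\infty$, then $\E\|e(S)\|_z^z\le(2^K\opt(P))^z$. If $z=\infty$, then $\|e(S)\|_\infty\le2^K\opt(P)$.
\end{lemma}

\begin{proof}
After $t$ rounds we keep a subspace $G$ orthogonal to $S$, of dimension at most $K-t$. Let $\rho_i=\dist(p_i,S+G)$. Initially $G$ is the span of an optimal solution, so $\|\rho\|_z\le\opt(P)$. After $K$ rounds $G=\{0\}$ and $\rho=e(S)$. If the procedure stops early, then $e(S)=0$.

Consider a round that picks $p_a$, and let $E_i=p_i-\Pi_Sp_i$ and $e_i=|E_i|$. If $G=\{0\}$ we keep $G$, and $\rho$ does not increase. Otherwise let $w\in G$ be a unit vector parallel to $\Pi_GE_a$, chosen arbitrarily if $\Pi_GE_a=0$, and let $G'=G\cap w^\perp$. Then $G'$ is orthogonal to $E_a$, and $w$ has distance $\rho_a/e_a$ from the line spanned by $E_a$. The vector $\Pi_GE_i$ is a vector of $G'$ plus a multiple of $w$ of length at most $e_i$. So the new distances satisfy $\rho_i'\le\rho_i+e_i\rho_a/e_a$, and
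$$\|\rho'\|_z\le\|\rho\|_z+\|e\|_z\,\rho_a/e_a .$$
For $z=\infty$ the last term is $\rho_a\le\|\rho\|_\infty$. For finite $z$ its $z$-th power has expectation $\sum_{a:e_a>0}\rho_a^z\le\|\rho\|_z^z$, and Minkowski's inequality gives $\E\|\rho'\|_z^z\le2^z\|\rho\|_z^z$. The lemma follows by induction.
\end{proof}

The next lemma provides the potential. For a solution $F$, the projection $\Pi_SF$ is a solution in $S$.

\begin{lemma}\label{lem:progress}
Let $F$ be an optimal solution for $P$, and suppose that $\|e(S_0)\|_z\le C\cdot\opt(P)$ with $C\ge1$. There are a non-negative function $\Phi$ on subspaces and numbers $\kappa_i\ge0$ such that $\Phi(S_0)\le4KC^2\opt(P)^2$, $\|\kappa\|_z\le K$, and for every subspace $S$ and every $i$,
$$\dist(p_i,\Pi_SF)\le\dist(p_i,F)+\sqrt{2\kappa_i\,e_i(S)\,\theta_i(S)},\qquad\text{where }\ \theta_i(S)=\sqrt{\Phi(S)-\Phi(S+p_i)} .$$
\end{lemma}

\begin{proof}
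Let $q_i$ be a point of $F$ nearest to $p_i$. The matrix with rows $q_i$ has rank at most $K$. Take an Auerbach basis of its column space in $\ell_z^n$. This gives at most $K$ basis vectors $\xi^a$ with $\|\xi^a\|_z=1$, and vectors $\omega^a\in\R^n$ of dual norm $1$ with $\langle\omega^a,\xi^{a'}\rangle$ equal to $1$ for $a=a'$ and $0$ otherwise. Put $y_a=\sum_i\omega^a_iq_i$, so that $q_i=\sum_a\xi^a_iy_a$. We define
$$\Phi(S)=\sum_a\dist(y_a,S)^2,\qquad\kappa_i=\sum_a|\xi_i^a| .$$
Clearly $\|\kappa\|_z\le K$. By H\"older's inequality, $\dist(y_a,S_0)\le\|(\dist(q_i,S_0))_i\|_z\le(C+1)\opt(P)$, which gives the bound on $\Phi(S_0)$.

Let $E_i=p_i-\Pi_Sp_i$. If $E_i\ne0$, then $\theta_i(S)^2=\sum_a\langle E_i,y_a\rangle^2/e_i(S)^2$. So in all cases $\langle E_i,q_i\rangle\le\kappa_ie_i(S)\theta_i(S)$. By orthogonality,
$$|p_i-\Pi_Sq_i|^2=|p_i-q_i|^2-|E_i-(q_i-\Pi_Sq_i)|^2+|E_i|^2\le|p_i-q_i|^2+2\langle E_i,q_i\rangle .$$
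Taking square roots finishes the proof.
\end{proof}

For finite $z$, the random choices of {\sc Augment} are enough to exhaust the potential.

\begin{theorem}\label{thm:dim}
Let $z<\infty$, $C=10\cdot2^K$ and $T=\lceil(40K^2C^2/\epsilon^2)^{2z}\rceil$. With probability at least $4/5$, the output $S$ of {\sc Augment}$(P,K+T)$ satisfies $\opt_S(P)\le(1+\epsilon)\opt(P)$.
\end{theorem}

\begin{proof}
Write $\opt=\opt(P)$, and let $S_t$ be the subspace after $K+t$ rounds. By Lemma \ref{lem:start} and Markov's inequality, $\|e(S_0)\|_z\le C\cdot\opt$ with probability at least $9/10$. Fix such an $S_0$, apply Lemma \ref{lem:progress}, and let $\Phi_0=4KC^2\opt^2$.

Let $\vartheta_t=\sqrt{\Phi(S_t)-\Phi(S_{t+1})}$. Then $\sum_{t<T}\vartheta_t^2\le\Phi_0$, and so
$$\sum_{t<T}\vartheta_t^z\le\Phi_0^{(z-1)/2}\sum_{t<T}\vartheta_t\le\Phi_0^{z/2}\sqrt T .$$
Let $X_t$ be the $\ell_z$-norm of the vector $(e_i(S_t)\theta_i(S_t))_i$. By the sampling rule,
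$$X_t^z=\|e(S_t)\|_z^z\cdot\E[\vartheta_t^z\mid S_t]\le(C\cdot\opt)^z\,\E[\vartheta_t^z\mid S_t].$$
Hence $\E\sum_{t<T}X_t^z\le(C\cdot\opt)^z\Phi_0^{z/2}\sqrt T$. With probability at least $9/10$, some $t<T$ therefore has
$$X_t\le10\,C\cdot\opt\cdot\sqrt{\Phi_0}\cdot T^{-1/(2z)}\le\frac{\epsilon^2\opt^2}{2K}.$$
For this $t$, Lemma \ref{lem:progress} and the Cauchy--Schwarz inequality give $\cost(P,\Pi_{S_t}F)\le\opt+\sqrt{2\|\kappa\|_zX_t}\le(1+\epsilon)\opt$. The solution $\Pi_{S_t}F$ lies in $S_T$.
\end{proof}

\section{Merging Solutions}\label{sec:merge}
We begin with a statement about spaces of functions. The functional $\varphi$ below plays the role of a limit along the set $J$.

\begin{lemma}\label{lem:limit}
Let $r,R,m\ge1$ be integers and $0<\eta\le1$, and let $c_0=r^2(1+\log_2(3r/\eta))$. There is $M=\tow_{O(r)}(m+R+1/\eta)$ with the following property. Suppose we are given $R$ linear spaces of real functions on $[M]$, each of dimension at most $r$ and each containing the constant function $1$. Then there is a set $J\subseteq[M]$ of size $m$, and for each space $V$ a linear functional $\varphi$ on $V$ with $\varphi(1)=1$, such that for every $g\in V$,
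$$|\varphi(g)|\le(1+\eta)|g(s)|\qquad\text{for all but at most $c_0$ indices $s\in J$.}$$
\end{lemma}

\begin{proof}
We describe the construction for one space $V$. The two colorings below are applied to all $R$ spaces together, by taking product colorings. Let $w_s\in V^*$ be evaluation at $s$. It is non-zero because $1\in V$.

\emph{General position.} Color each set $\{s_1<\dots<s_r\}$ by the largest $\rho\le r$ for which $w_{s_1},\dots,w_{s_\rho}$ are linearly independent. Take a monochromatic set, delete its last $r$ elements, and call the rest $J_1$. Any $\rho$ of the vectors $w_s$ with $s\in J_1$ are independent, and any $\rho+1$ are dependent. We identify their span with $\R^\rho$. The restrictions to $J_1$ of the functions in $V$ are then exactly the linear functions of $w_s$.

\emph{Cross ratios.} Suppose $\rho\ge2$ and let $0\le a\le\rho-2$. Split an increasing sequence of $\rho+2$ indices into its first $a$ indices $A$, its next four indices $i<s<t<l$, and its last $\rho-2-a$ indices $B$. For indices $x,y$ write $[xy]=\det(w_A,w_x,w_y,w_B)$, and set
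$$\chi_a=\frac{[it]\,[sl]}{[is]\,[tl]}.$$
Color each $(r+2)$-element subset of $J_1$ by the sign of the determinant of its first $\rho$ vectors and, for each $a$, by whether its first $\rho+2$ indices have $\chi_a\ge2$. Take a monochromatic set, delete its last $r+2$ elements, and call the rest $J_2$.

After negating a coordinate if necessary, all determinants of $\rho$ vectors in increasing order from $J_2$ are positive. Now fix $a$, and choose $A$, $B$ and five indices between them from $J_2$. The bracket is an alternating form on the quotient of $\R^\rho$ by the span of $w_A$ and $w_B$, which is a plane. By Claim \ref{cl:cross}, some four of the five indices have $\chi_a\ge2$. As the coloring is constant, $\chi_a\ge2$ holds for every $a$ and every increasing sequence in $J_2$.

\emph{A basis.} Let $\alpha_1<\alpha_2<\cdots$ be the first elements of $J_2$, and $\beta_1>\beta_2>\cdots$ its last elements. Let $J_3$ be $J_2$ without its first $r$ and last $r$ elements. For $0\le a\le\rho-1$ define
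$$g_a(s)=\det(w_{\alpha_1},\dots,w_{\alpha_a},w_s,w_{\beta_{\rho-1-a}},\dots,w_{\beta_1}).$$
These functions are linear in $w_s$ and positive on $J_3$. The function $g_a$ vanishes at $\alpha_1,\dots,\alpha_a$ and not at $\alpha_{a+1}$. So they form a basis of the restriction of $V$ to $J_2$.

For $a\le\rho-2$ take $A=(\alpha_1,\dots,\alpha_a)$, $i=\alpha_{a+1}$, $l=\beta_{\rho-1-a}$ and $B=(\beta_{\rho-2-a},\dots,\beta_1)$. Then $g_{a+1}(s)=[is]$ and $g_a(s)=[sl]$. For $s<t$ in $J_3$ we obtain
$$\frac{g_{a+1}(t)/g_a(t)}{g_{a+1}(s)/g_a(s)}=\chi_a\ge2 .$$
If $\rho=1$, we simply take $g_0=1$. In either case Claim \ref{cl:dominant} applies on $J_3$, and we use it with parameter $\eta/3$.

\emph{The functional.} Write $g=\sum_ay_a(g)g_a$ for the expansion of $g\in V$ on $J_2$. By Claim \ref{cl:dominant} for the function $1$, all but $c_0$ indices $s\in J_3$ have some $a$ with
\begin{equation}\label{eq:one}
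|y_a(1)|\,g_a(s)\ge\frac1{1+\eta/3}.
\end{equation}
If $|J_3|\ge mr^R+Rc_0$, the pigeonhole principle gives a set $J\subseteq J_3$ of size $m$ such that, in each space, a single $a$ satisfies (\ref{eq:one}) for all $s\in J$. Define $\varphi(g)=y_a(g)/y_a(1)$. By Claim \ref{cl:dominant} for $g$, all but $c_0$ indices $s\in J$ satisfy
$$|g(s)|\ge(1-\eta/3)|y_a(g)|\,g_a(s)\ge\frac{1-\eta/3}{1+\eta/3}|\varphi(g)|\ge\frac{|\varphi(g)|}{1+\eta}.$$
Both colorings use $2^{O(rR)}$ colors on sets of size at most $r+2$. So Fact \ref{fact:ramsey} gives the bound on $M$.
\end{proof}

\begin{lemma}[Merging Lemma]\label{lem:merge}
Let $\dim S=D$. There is an integer $c=O(kDj^2\log(2j/\epsilon))$ such that for every $m$ the following holds with some $M=\tow_{O(j)}(m+kD+1/\epsilon)$. Given solutions $F^1,\dots,F^M$ in $S$, there are a set $J\subseteq[M]$ of size $m$ and a solution $F^*$ in $S$ such that for every $p\in\R^d$,
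$$\dist(p,F^*)\le(1+\epsilon)\dist(p,F^s)\qquad\text{for all but at most $c$ indices $s\in J$.}$$
Both can be computed, in the coordinates of $S$, in time $\tow_{O(j)}(m+kD+1/\epsilon)$.
\end{lemma}

\begin{proof}
If $D\le j$, let every flat of $F^*$ be $S$. Otherwise enlarge all given flats inside $S$ to dimension exactly $j$, which only makes the claim stronger. By (\ref{eq:extra}), which holds for any point, it suffices to consider $p\in S$.

Let $\eta=\epsilon/3$ and cut $[-1,1]$ into intervals of length at most $\eta/D$. Classify each solution by the intervals that contain the entries of the $k$ projection matrices onto its direction spaces. There are at most $\lceil2D/\eta\rceil^{kD^2}$ classes, and we keep the largest. Within it, for each $t$, the projections of the flats $F_t^s$ differ by at most $\eta$ in operator norm.

For each $t$ choose orthonormal coordinates $(u,q)\in\R^j\times\R^{D-j}$ in which one of these flats has direction space $\R^j\times\{0\}$. By Claim \ref{cl:graph}, $F_t^s=\{q=L^su+o^s\}$, where we suppress the dependence on $t$. For each $l\le D-j$, let $V_{t,l}$ be the space spanned by the constant $1$ and the functions $s\mapsto o^s_l$ and $s\mapsto L^s_{l,a}$ for $a\le j$. Apply Lemma \ref{lem:limit} to these spaces, with $r=j+2$ and $R\le kD$. Let $o_l^*$ and $L^*_{l,a}$ be the values of the functional of $V_{t,l}$ on these functions, and put $F_t^*=\{q=L^*u+o^*\}$.

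Fix $p\in S$, and let $(u,q)$ be its coordinates for a given $t$. The function $g(s)=(q-L^su-o^s)_l$ lies in $V_{t,l}$, and $\varphi(g)=(q-L^*u-o^*)_l$. Discard the exceptional indices of these functions for all $t$ and $l$. There are at most $c=\lceil kDc_0\rceil$ of them. For every remaining $s\in J$ and every $t$,
$$\dist(p,F_t^*)\le|q-L^*u-o^*|\le(1+\eta)|q-L^su-o^s|\le\frac{1+\eta}{\sqrt{1-\eta^2}}\dist(p,F^s_t)\le(1+\epsilon)\dist(p,F^s_t).$$
Taking the minimum over $t$ proves the inequality. The construction uses only linear algebra and exhaustive search over subsets of $[M]$, which gives the running time.
\end{proof}

\section{Clustering for Sums of Powers of Distances}\label{sec:sum}
We now work in a fixed subspace $S$ of dimension $D$, with the points given in reduced coordinates. Let $v$ be as in Claim \ref{cl:vc}. We identify a subset of $P$ with its set of indices. The first step finds a good solution if a few points may be excused. We include $z=\infty$ for use in the next section.

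\begin{lemma}\label{lem:excuse}
Let $\mu$ be a distribution on $P$ with all $\mu_i>0$, let $1/\delta$ be a positive integer, and let $0<\beta<1$. There is $N=O((v+\log(1/\beta))/(\epsilon\delta)^2)$ such that in $O(vn)+N^{O(v)}$ time one can compute a solution $F$ in $S$ and a set $B\subseteq P$ with $\mu(B)\le\delta$ and the following guarantee, with probability at least $1-\beta$.
\begin{enumerate}
\item If $z<\infty$, then $\cost(P\setminus B,F)\le(1+5\epsilon)\opt_S(P)$.
\item If $z=\infty$, the algorithm also returns a set $Q\subseteq P$ of at most $N$ points and the value $\opt_S(Q)$, and $\cost(P\setminus B,F)\le\opt_S(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda_i=\mu_i^{1/z}$, with $\lambda_i=1$ for $z=\infty$, and let $\psi_F(i)=\dist(p_i,F)/\lambda_i$. Let $\alpha=\epsilon\delta/4$. Draw $N\ge v/\alpha^2$ samples from $\mu$, with $\alpha N$ an integer. Let $H_F(t)$ be the measure of $\{i:\psi_F(i)>t\}$, and let $\hat H_F(t)$ be the fraction of the samples in this set. By Claim \ref{cl:vc} and Fact \ref{fact:sample}, with probability at least $1-\beta$ we have $|H_F(t)-\hat H_F(t)|\le\alpha$ for all $F$ in $S$ and all $t\ge0$. We assume this from now on.

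If $z=\infty$, let $Q$ be the set of samples. Compute $\opt_S(Q)$ and an optimal solution $F$ for $Q$ by Fact \ref{fact:alg}. The set $B=\{i:\dist(p_i,F)>\opt_S(Q)\}$ contains no sample, so $\mu(B)\le\alpha\le\delta$.

Now let $z<\infty$. Remove the $\alpha N$ largest values of $\psi_F$ on the sample, and let $X(F)$ be the $\ell_z$-norm of the remaining values. Then
$$\cost(P,F)^z=\int_0^\infty H_F(t)\,d(t^z),\qquad\frac{X(F)^z}N=\int_0^\infty\max\{\hat H_F(t)-\alpha,0\}\,d(t^z).$$
It follows that $\min_FX(F)^z/N\le\opt_S(P)^z$. We show below how to find $F$ with $X(F)\le(1+2\epsilon)\min X$. Given $F$, let $t_0$ be the least $t\ge0$ with $H_F(t)\le\delta$, and let $B=\{i:\psi_F(i)>t_0\}$. Weighted selection finds $t_0$ in linear time. For $t<t_0$ we have $H_F(t)>\delta$, and so $\hat H_F(t)-\alpha\ge H_F(t)-2\alpha\ge(1-\epsilon/2)H_F(t)$. Hence
$$\cost(P\setminus B,F)^z\le\int_0^{t_0}H_F(t)\,d(t^z)\le(1+\epsilon)\frac{X(F)^z}N\le(1+\epsilon)(1+2\epsilon)^z\,\opt_S(P)^z,$$
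which gives the first guarantee.

It remains to minimize $X$ approximately. By Fact \ref{fact:alg}, compute the minimum $t^*$ over $F$ of the largest remaining value, along with a minimizer. If $t^*=0$ we are done. Otherwise $t^*\le\min X\le Nt^*$. Consider the thresholds $t^*(1+\epsilon)^l$ for $|l|\le\lceil\log_{1+\epsilon}(N/\epsilon)\rceil$. There are $O(N)$ of them. For every sample $i$, every threshold $t$, and each flat $F_a$ of the unknown solution, form the polynomial $\dist(p_i,F_a)^2-t^2\lambda_i^2$. By Fact \ref{fact:alg}, compute one solution for every sign vector of these polynomials, and return the one with the least $X$.

To see that this works, let $F'$ minimize $X$ and let $F$ be the computed solution with the same signs. On the samples that remain for $F'$ we have $\psi_{F'}(i)\le Nt^*$, and so $\psi_F(i)\le\max\{(1+\epsilon)\psi_{F'}(i),\epsilon t^*/N\}$. Thus $X(F)\le(1+\epsilon)X(F')+\epsilon t^*\le(1+2\epsilon)X(F')$.
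\end{proof}

Next we make sure that no point is excused often.

\begin{algorithm}[H]
\caption{Reweighting and Merging}
\begin{algorithmic}[1]
\Procedure{Reweight}{$P,S,\gamma,m,\beta$}
\State Let $M$ be given by Lemma \ref{lem:merge} for $m$, and let $1/\delta=\max\{2^M,\lceil n^\gamma\rceil\}$
\State Give every point weight $1$
\For{$s=1,\dots,M$}
\State Let $\mu$ be the distribution proportional to the weights
\State Compute $F^s$ and $B_s$ by Lemma \ref{lem:excuse}, with failure probability $\beta/M$
\State Multiply the weight of every point of $B_s$ by $1/\delta$
\EndFor
\State \Return the solution $F^*$ that Lemma \ref{lem:merge} computes from $F^1,\dots,F^M$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:reweight}
Let $b=1+1/\gamma$, and let $J$ and $c$ be as in Lemma \ref{lem:merge}. Suppose that all calls to Lemma \ref{lem:excuse} succeed. Then for every $i$ there are at least $m-c-b$ indices $s\in J$ with $i\notin B_s$ and $\dist(p_i,F^*)\le(1+\epsilon)\dist(p_i,F^s)$.
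\end{lemma}

\begin{proof}
Since $\mu(B_s)\le\delta$, each round at most doubles the total weight. So the final total is at most $2^Mn\le\delta^{-b}$. A point that lies in $x$ of the sets $B_s$ has final weight $\delta^{-x}$, and thus $x\le b$. Lemma \ref{lem:merge} excludes at most $c$ further indices.
\end{proof}

\begin{theorem}\label{thm:sum}
Let $z\ge1$ be a rational constant. Given $P\subseteq\R^d$, $j$, $k$ and $\epsilon$, one can compute in $f\cdot(\nnz(P)+n+d)$ time a solution $F$ such that $\cost(P,F)\le(1+\epsilon)\opt(P)$ with probability at least $2/3$. Here $f\le\tow_{O(j)}(k/\epsilon)$.
\end{theorem}

\begin{proof}
Compute $S$ by Theorem \ref{thm:dim}, along with the reduced coordinates. Its dimension is $D\le(2^K/\epsilon)^{O(z)}$. Let $C_0$ be an integer constant such that the term $N^{O(v)}$ in Lemma \ref{lem:excuse} is at most $N^{C_0v}$. We choose the parameters in the order
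$$\gamma=\frac1{2C_0v},\qquad b=1+\frac1\gamma,\qquad m=(c+b)\Big(1+\frac1\epsilon\Big),$$
and run {\sc Reweight} with $\beta=1/10$. None of $v$, $c$ and $b$ depends on $m$ or $n$, so $M\le f$. Each round has $N\le f\cdot n^{2\gamma}$ and therefore takes $O(vn)+N^{C_0v}\le f\cdot n$ time. Writing $F^*$ in the original coordinates takes $f\cdot d$ time.

All steps succeed with probability at least $4/5-1/10>2/3$. In that case Lemma \ref{lem:reweight} gives, for every $i$,
$$\dist(p_i,F^*)^z\le\frac{(1+\epsilon)^z}{m-c-b}\sum_{s\in J:\ i\notin B_s}\dist(p_i,F^s)^z .$$
We sum over $i$ and use $m/(m-c-b)=1+\epsilon$ to get
$$\cost(P,F^*)^z\le\frac{(1+\epsilon)^z}{m-c-b}\sum_{s\in J}\cost(P\setminus B_s,F^s)^z\le(1+\epsilon)^{z+1}(1+5\epsilon)^z\,\opt_S(P)^z .$$
Since $\opt_S(P)\le(1+\epsilon)\opt(P)$, the theorem follows after dividing $\epsilon$ by a constant.
\end{proof}

\section{Clustering for the Maximum Distance}\label{sec:max}
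From now on $z=\infty$. We first show that inside a subspace of bounded dimension, a bounded number of points nearly determines the optimum.

\begin{lemma}\label{lem:helly}
Let $\dim S\le D$. There is an integer $h=\tow_{O(j)}(kD+1/\epsilon)$ such that every $Q\subseteq P$ has a subset $W$ of at most $h$ points with $\opt_S(Q)\le(1+\epsilon)\opt_S(W)$.
\end{lemma}

\begin{proof}
Let $M$ be given by Lemma \ref{lem:merge} for $m=c+6v+1$. We may assume that $M$ exceeds $v$ and any given absolute constant. Let $\delta=1/(2M^2)$, and let $h=O(v/\delta^2)$ be the sample size of Fact \ref{fact:sample} for $\alpha=\delta$ and $\beta=1/2$. Then $h+1\le M^6$.

Let $\tau$ be the maximum of $\opt_S(W)$ over subsets $W\subseteq Q$ of size at most $h$. Say that a solution $F$ in $S$ \emph{misses} $p\in Q$ if $\dist(p,F)>\tau$. Suppose that under some distribution on $Q$, every solution misses a set of measure more than $\delta$. By Claim \ref{cl:vc} and Fact \ref{fact:sample}, there is then a set $W$ of at most $h$ points such that every solution misses one of them. This means $\opt_S(W)>\tau$, a contradiction.

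There are only finitely many different missed sets. So by the minimax theorem there is a distribution on finitely many solutions under which every point is missed with probability at most $\delta$. Apply Fact \ref{fact:sample} to the dual set system. We obtain a list of $h$ solutions in which every point is missed by at most a $2\delta$ fraction. By the Sauer--Shelah lemma, the points define at most $(h+1)^v\le M^{6v}$ different sublists of solutions that miss them.

Draw $F^1,\dots,F^M$ independently and uniformly from the list. A fixed sublist receives more than $6v$ draws with probability at most $(2\delta M)^{6v+1}=M^{-6v-1}$. Hence there is an outcome in which every point of $Q$ is missed by at most $6v$ of the $F^s$. Merge these solutions by Lemma \ref{lem:merge}. Since $m>c+6v$, every $p\in Q$ has an index $s$ with $\dist(p,F^*)\le(1+\epsilon)\dist(p,F^s)\le(1+\epsilon)\tau$.
\end{proof}

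Such a set can be found in linear time, together with a solution that it certifies.

\begin{lemma}\label{lem:witness}
Let $\dim S\le D\le f$ and $1/f\le\beta<1$, and let $h$ be as in Lemma \ref{lem:helly}. Given the reduced coordinates, one can compute in $f\cdot n$ time a solution $F_S$ in $S$ and a set $W_S\subseteq P$ of at most $h$ points such that, with probability at least $1-\beta$,
$$\cost(P,F_S)\le(1+\epsilon)^2\,\opt_S(W_S).$$
\end{lemma}

\begin{proof}
With $C_0$ as in the proof of Theorem \ref{thm:sum}, let $\gamma=1/(2\max\{C_0v,h\})$, $b=1+1/\gamma$ and $m=c+b+1$. Run {\sc Reweight} and let $F_S=F^*$. Of the $M$ sets returned by Lemma \ref{lem:excuse}, let $Q$ be one with the largest value $\opt_S(Q)$. By Lemma \ref{lem:reweight}, $\cost(P,F_S)\le(1+\epsilon)\opt_S(Q)$.

Compute $\opt_S(W)$ by Fact \ref{fact:alg} for all subsets $W\subseteq Q$ of size at most $h$, and let $W_S$ attain the maximum. Lemma \ref{lem:helly} gives the claimed inequality. We have $M\le f$ and $N\le f\cdot n^{2\gamma}$. So both the rounds of {\sc Reweight} and the search over at most $(N+1)^h$ subsets take $f\cdot n$ time.
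\end{proof}

We now let the sets $W_S$ supply the directions for the augmentation.

\begin{algorithm}[H]
\caption{Augmentation by Certificates}
\begin{algorithmic}[1]
\Procedure{MaxClustering}{$P$}
\State Let $C=2^K$ and $T=16K^3C^4/\epsilon^4$
\State Let $S_0$ be the output of {\sc Augment}$(P,K)$, and let $Q$ be the set of points it picked
\State Make $S_0$ the root of a tree
\For{each node $S$ of the tree}
\State Compute $F_S$ and $W_S$ by Lemma \ref{lem:witness} with $D=K+T$, and add $W_S$ to $Q$
\State If $S$ has depth less than $T$, give it a child $S+p$ for every $p\in W_S$
\EndFor
\State \Return $Q$ and the solution $F_S$ of least cost on $P$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:max}
Let $z=\infty$. Given $P\subseteq\R^d$, $j$, $k$ and $\epsilon$, one can compute in $f\cdot(\nnz(P)+n+d)$ time a solution $F$ and a set $Q\subseteq P$ of at most $f$ points such that, with probability at least $2/3$,
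$$\cost(P,F)\le(1+\epsilon)\opt(Q)\le(1+\epsilon)\opt(P).$$
Here $f\le\tow_{O(j)}(k/\epsilon)$.
\end{theorem}

\begin{proof}
We run {\sc MaxClustering}. The tree has at most $(T+1)h^T\le f$ nodes, which gives the running time and the bound on $|Q|$. The number $h$ does not depend on $\beta$. So we may take $\beta=1/(3(T+1)h^T)$, and all calls to Lemma \ref{lem:witness} succeed with probability at least $2/3$. Assume that they do.

Let $Q$ be the final set, let $\tau=\opt(Q)$, and let $F'$ be an optimal solution for $Q$. The points picked by {\sc Augment} belong to $Q$, so they also form a valid run of {\sc Augment}$(Q,K)$. By Lemma \ref{lem:start} for $Q$, every $p_i\in Q$ has $e_i(S_0)\le C\tau$. Apply Lemma \ref{lem:progress} to $Q$ and $F'$, and let $\theta_0=\epsilon^2\tau/(2KC)$.

Walk down from the root as follows. If the current node $S$ has a point $p_i\in W_S$ with $\theta_i(S)>\theta_0$, move to the child $S+p_i$, and otherwise stop. Each move lowers $\Phi$ by more than $\theta_0^2$, while $\Phi(S_0)\le4KC^2\tau^2=T\theta_0^2$. So the walk stops after fewer than $T$ moves. At the final node $S$, every $p_i\in W_S$ has $\theta_i(S)\le\theta_0$, $\kappa_i\le K$ and $e_i(S)\le C\tau$. Hence
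$$\dist(p_i,\Pi_SF')\le\tau+\sqrt{2K\cdot C\tau\cdot\theta_0}=(1+\epsilon)\tau .$$
Thus $\opt_S(W_S)\le(1+\epsilon)\tau$, and Lemma \ref{lem:witness} gives $\cost(P,F_S)\le(1+\epsilon)^3\tau$. Finally, $\tau\le\opt(P)$ because $Q\subseteq P$. The theorem follows after dividing $\epsilon$ by a constant.
\end{proof}

Since the algorithm succeeds with positive probability, we obtain the Helly-type theorem.

\begin{corollary}\label{cor:helly}
There is $f\le\tow_{O(j)}(k/\epsilon)$ such that the following holds for every $d$ and every finite $P\subseteq\R^d$. If every subset of at most $f$ points of $P$ lies within distance $\tau$ of a union of $k$ flats of dimension at most $j$, then $P$ lies within distance $(1+\epsilon)\tau$ of such a union.
\end{corollary}

\appendix
\section{Appendix}

\begin{proof}(of Claim \ref{cl:graph})
A unit vector $(u,q)$ in the direction space of $F$ has $|q|\le\eta$, and so $|u|\ge\sqrt{1-\eta^2}>0$. Hence this $j$-dimensional space is the graph of a linear map $L$ with $\|L\|\le\eta/\sqrt{1-\eta^2}$. The map $(u,q)\mapsto q-Lu-o$ vanishes on $F$ and has Lipschitz constant at most $\sqrt{1+\|L\|^2}\le1/\sqrt{1-\eta^2}$.
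\end{proof}

\begin{proof}(of Claim \ref{cl:cross})
Choose coordinates in which the form is the determinant and $w_5=(0,1)$. The other four vectors then have a positive first coordinate. Both ratios are unchanged if we scale a vector by a positive number. So we may assume that $w_a=(1,x_a)$ for $a\le4$, with $x_1<x_2<x_3<x_4$. The two ratios are
$$\frac{x_3-x_1}{x_2-x_1}\cdot\frac{x_4-x_2}{x_4-x_3}\ge\frac{x_4-x_2}{x_4-x_3}\qquad\text{and}\qquad\frac{x_4-x_2}{x_3-x_2}.$$
The denominators $x_4-x_3$ and $x_3-x_2$ add up to $x_4-x_2$, so one of the ratios is at least $2$.
\end{proof}

\begin{proof}(of Claim \ref{cl:dominant})
Let $a<a'$ with $y_a,y_{a'}\ne0$. The ratio $|y_{a'}g_{a'}|/|y_ag_a|$ at least doubles at every step. So it lies in $[\eta/r,r/\eta]$ for at most $1+2\log_2(r/\eta)$ elements. Discard these elements for all of the at most $r^2/2$ pairs. At each remaining element, every term other than the largest is at most $\eta/r$ times the largest in absolute value, and both inequalities follow.
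\end{proof}

\begin{proof}(of Claim \ref{cl:vc})
Let $\hat p_i\in\R^{D'}$, with $D'=O(D^2)$, list the monomials of degree one and two in the coordinates of $\Pi_Sp_i$, followed by $e_i(S)^2$ and $\lambda_i^2$. By (\ref{eq:extra}), the condition $\dist(p_i,F)>t\lambda_i$ says that $\hat p_i$ satisfies $k$ strict affine inequalities that depend only on $F$ and $t$. One inequality selects at most $(N+1)^{D'+1}$ different subsets of $N$ points. So the set system has at most $(N+1)^{k(D'+1)}$ traces on $N$ points. Dually, $N$ pairs $(F,t)$ give $kN$ inequalities, and these have at most $(kN+1)^{D'}$ patterns of truth values on $\R^{D'}$. Both counts are less than $2^N$ once $N$ exceeds a large constant times $kD^2\log(2kD)$.
\end{proof}

\end{document}
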